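\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Groups Elementarily Equivalent to a Finitely Generated Nilpotent Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

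\section*{Abstract}
We describe all groups elementarily equivalent to an arbitrary finitely generated nilpotent group. This solves a problem of Myasnikov and Sohrabi. We also determine the torsion-free groups for which their answer in the free nilpotent case, abelian deformations of Hall completions, remains correct.

\tableofcontents

\section{Introduction}

This paper determines, in algebraic terms, every group that has the same first-order theory as a given finitely generated nilpotent group.

\subsection{The elementary classification problem}

The elementary classification problem for a group $G$ asks for a construction of all groups $H\equiv G$, finitely generated or not. For abelian groups it is answered by Szmielew's invariants~\cite{Szm}. Nilpotent groups are harder because they interpret arithmetic: Mal'cev~\cite{Mal} recovered the ring $R$ from the group $UT_3(R)$. Any answer must therefore take the rings $R\equiv\Z$ as given, and explain how the groups are built from them.

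\subsection{Earlier work on nilpotent groups}

Finitely generated models are well understood. Zilber~\cite{Zil} found elementarily equivalent finitely generated nilpotent groups that are not isomorphic. Oger~\cite{Oger} proved that two finitely generated nilpotent groups $G$, $H$ are elementarily equivalent exactly when $G\times\Z\cong H\times\Z$.

Arbitrary models have been described for particular families. Belegradek~\cite{Bel} showed that the models of $Th(UT_n(\Z))$ are the groups $UT_n(R)$, $R\equiv\Z$, with the product twisted by symmetric 2-cocycles. Myasnikov and Sohrabi proved the corresponding theorem for free nilpotent groups of finite rank, first in class 2~\cite{MS09} and then in every class~\cite{MS11}. In their terminology, the models are the \emph{abelian deformations} of the Hall completions $G^R$, $R\equiv\Z$. They posed the case of an arbitrary finitely generated nilpotent group as Problem~2 of~\cite{MS13}.

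Recently Sohrabi~\cite{Soh}, continuing~\cite{MOS}, took up the parallel question for rings with finitely generated additive group, as a step toward this problem. He treats rings whose largest ring of scalars is bi-interpretable with $\Z$, and leaves the general case open. By Aschenbrenner, Kh\'elif, Naziazeno and Scanlon~\cite{AKNS}, this hypothesis excludes rings of scalars such as $\Z\times\Z$ and $\Z[\eps]$, $\eps^2=0$.

\subsection{Results and plan of the paper}

Let $G$ be any finitely generated nilpotent group, possibly with torsion. Let $\g$ be its rational Lie algebra, with center $\z$ and derived algebra $\g'$, and let $\wh G$ be its profinite completion. Let $C$ be the largest commutative $\Q$-algebra over which the bracket $\g/\z\times\g/\z\to\g'$ is bilinear and the natural map $\g'\to\g/\z$ is linear. The group $G$ determines an order $P$ in $C$. Consider the following construction, which is made precise in Sections~\ref{prel}--\ref{groups}.

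\begin{enumerate}
\item Choose a \emph{deformation} of $P$. This is a flat commutative $P$-algebra $A$ such that, for each minimal prime $\p$ of $P$, we have $A/\p A\cong (P/\p)\otimes R_\p$ for some ring $R_\p\equiv\Z$. It comes with a canonical map $A\to P\otimes\wh\Z$.
\item Form a Lie algebra $\h$ with $\h/Z(\h)=(\g/\z)\otimes_PA$ and $\h'=\g'\otimes_PA$. It is unique up to an abelian direct summand, which is allowed only if $\z\not\subseteq\g'$.
\item Choose a linear map $\theta:\h\to\g\otimes\wh\Z$ that induces the canonical maps on $\h/Z(\h)$ and $\h'$, and maps $Z(\h)$ onto a dense subset of $\z\otimes\wh\Z$.
\end{enumerate}
We call $(\h,\theta)$ an \emph{$A$-form} of $\g$. Let $G(\h,\theta)$ be the fiber product of the groups $\h$ and $\wh G$ over $\g\otimes\wh\Z$.

\begin{thm}\label{main}
Let $G$ be a finitely generated nilpotent group. A group $H$ is elementarily equivalent to $G$ if and only if $H\cong G(\h,\theta)$ for some deformation $A$ of $P$ and some $A$-form $(\h,\theta)$ of $\g$.
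\end{thm}

The main new ingredient is the following theorem on rings. The difficulty is that when $P$ has nilpotent elements, $A$ need not contain lifts of the rings $R_\p$.

\begin{thm}\label{rings}
Let $P$ be a commutative ring whose additive group is free of finite rank, and let $A$ be a commutative $P$-algebra. The map $P\to A$ is an elementary embedding if and only if $A$ is a deformation of $P$.
\end{thm}

Free nilpotent groups of class at least 2 have $C=\Q$ and $\z\subseteq\g'$ (see~\cite{MS09,MS11}). The next theorem therefore contains the descriptions of their models, and gives the exact range in which that form of answer is valid.

\begin{thm}\label{range}
Let $G\ne1$ be finitely generated, torsion-free and nilpotent. The models of $Th(G)$ are precisely the abelian deformations of the Hall completions $G^R$, $R\equiv\Z$, if and only if $\z\subseteq\g'$ and $C$ is a field.
\end{thm}

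For example, some model of $Th(UT_3(\Z[\eps]))$ is not an abelian deformation of a Hall completion of that group over any binomial domain.

Several of our tools come from earlier work. The ring of scalars and its interpretation are due to Myasnikov~\cite{Mya}; see also~\cite{MOS,Soh}. Removing symmetric cocycles in an ultrapower is the method of~\cite{Bel,MS09}. The fiber product is the arithmetic square of localization theory~\cite{HMR}. The relevance of derivations of nonstandard models to $\Z[\eps]$ was discovered in~\cite{AKNS}. We also rely on a theorem of Gabber and Ramero~\cite{GR}.

Section~\ref{prel} fixes notation, and Section~\ref{defs} proves Theorem~\ref{rings}. The groups $G(\h,\theta)$ are introduced in Section~\ref{groups}. Sections~\ref{char} and~\ref{conv} prove the two directions of Theorem~\ref{main}. Section~\ref{abel} compares our construction with abelian deformations and proves Theorem~\ref{range}.

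\section{Preliminaries and notation}\label{prel}

Throughout, $G$ is a finitely generated nilpotent group and $T$ is its finite torsion subgroup. Rings other than Lie rings are commutative with unit. Unadorned tensor products are over $\Z$.

\subsection{Nilpotent groups and their completions}

We use standard facts from \cite{Hall}, \cite[Chapter 6]{Seg} and \cite{RZ}. A nilpotent Lie $\Q$-algebra is regarded as a group under the Campbell--Hausdorff product. Thus $x^n=nx$, and $xz=x+z$ for central $z$.

Every nilpotent group $H$ has a \emph{Mal'cev completion} $\rho:H\to\h$. This is a homomorphism to such an algebra whose kernel is the torsion subgroup and whose image contains a positive multiple of every element. It is unique and functorial. Let $\rho:G\to\g$ be the completion of $G$. The additive span $\Lambda$ of $\rho(G)$ is a lattice. Fix $m\geq1$ such that $L=m\Lambda$ is a Lie subring contained in $\rho(G)$.

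If $M$ is a finitely generated abelian group or a finite-dimensional $\Q$-space, put $\wh M=M\otimes\wh\Z$. For a $\Q$-space $X$, the compact groups $\wh M$, with $M$ a lattice in $X$, form a basis of neighborhoods of $0$ in $\wh X$. The subgroup $X$ is dense in $\wh X$.

In Mal'cev coordinates, the groups $G/T$, $\wh G/T$, $\g$ and $\wh\g$ are given by one polynomial law over $\Z$, $\wh\Z$, $\Q$ and $\wh\Q$. In particular $\rho$ extends to a continuous map $\rho:\wh G\to\wh\g$ with kernel $T$, which is the Mal'cev completion of $\wh G$. Its image is compact and open, contains $\wh L$ and spans $\wh\Lambda$. Moreover
\begin{equation}\label{square}
G=\{g\in\wh G:\rho(g)\in\g\}.
\end{equation}
Every continuous surjective endomorphism of $\wh G$ is an automorphism. The group $\Aut(\wh G)$ is profinite. It acts continuously on the Lie algebra $\wh\g$ and preserves $\wh L$.

\subsection{Model theory}

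Ultrapowers are denoted by $X^*$. We use the following facts from~\cite{CK}.
\begin{itemize}
\item If $X\equiv Y$, then $X$ embeds elementarily in an ultrapower of $Y$ (Frayne), and $X^*\cong Y^*$ for some ultrafilter (Keisler--Shelah).
\item Every infinite cardinal $\kappa$ carries a regular ultrafilter. It is countably incomplete, and $|X^*|=|X|^\kappa$ for infinite $X$.
\item Finite direct products preserve elementary embeddings.
\end{itemize}
If $R\equiv\Z$, then $\Z\preceq R$, the ring $R$ is a B\'ezout domain, and $R/nR=\Z/n\Z$ for $n\geq1$. Finitely generated torsion-free modules over a B\'ezout domain are free. By J.~Robinson~\cite{Rob}, $\Z$ is definable in every number field, and hence in each of its orders.

\subsection{The ring of scalars}

Put $V=\g/\z$ and $W=\g'$. Let $\pi:\g\to V$ be the projection, let $\delta=\pi|_W$, and let $N=\ker\delta=\z\cap\g'$. The bracket induces a non-degenerate alternating map $\beta:V\times V\to W$ whose values span $W$. Define
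\[
C=\{(\phi,\psi)\in\End_\Q V\times\End_\Q W:\ \beta(\phi x,y)=\psi\beta(x,y)\text{ for all }x,y,\ \ \phi\delta=\delta\psi\}.
\]
Since $\beta$ is alternating, also $\beta(x,\phi y)=\psi\beta(x,y)$. Each of $\phi,\psi$ determines the other. The ring $C$ is commutative, because $\beta(\phi_1x,\phi_2y)$ equals both $\psi_1\psi_2\beta(x,y)$ and $\psi_2\psi_1\beta(x,y)$. The same definition gives a commutative ring $C(\h)$ for every Lie $\Q$-algebra $\h$.

Put $V_0=\pi(L)$, $W_0=[L,L]$ and
\[
P=\{c\in C: cV_0\subseteq V_0\}.
\]
This is an order in $C$. It preserves $W_0$ and does not depend on $m$. If $\g$ is abelian, $P$ is the zero ring. Let $\B$ be the three-sorted structure $(P,V_0,W_0)$ with its ring and module operations and the maps $\beta,\delta$.

\section{Deformations of the ring of scalars}\label{defs}

In this section $P$ is any ring whose additive group is free of finite rank, and $C=P\otimes\Q$. For each minimal prime $\p$, the ring $P/\p$ is an order in a number field.

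\subsection{Definition of deformations}

\begin{defn}
A \emph{deformation} of $P$ is a flat $P$-algebra $A$ such that, for every minimal prime $\p$ of $P$, there are a ring $R_\p\equiv\Z$ and an isomorphism of $P$-algebras $A/\p A\cong(P/\p)\otimes R_\p$.
\end{defn}

For a $P$-module $M$, write $M_A=M\otimes_PA$.

\begin{lem}\label{finite}
Let $A$ be a deformation of $P$.
\begin{enumerate}
\item For every finite $P$-module $M$, the map $M\to M_A$ is bijective.
\item There is a unique $P$-algebra map $\alpha:A\to\wh P$. It induces maps $\alpha:M_A\to\wh M$ for all finitely generated $P$-modules and $C$-modules $M$.
\item If $X$ is a finitely generated $C$-module and $M\subseteq X$ is a $P$-invariant lattice, then $M_A=\{x\in X_A:\alpha(x)\in\wh M\}$.
\end{enumerate}
\end{lem}
\begin{proof}
By flatness and induction on length, (1) reduces to $M=P/\mathfrak m$ with $\mathfrak m$ maximal. Choose a minimal prime $\p\subseteq\mathfrak m$. Then $M_A=M\otimes R_\p=M$.

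In particular $A/nA=P/nP$ for all $n\geq1$, which gives (2).

The module $X/M$ is a directed union of finite modules, so $X/M\to X_A/M_A$ is bijective. Its composite with $\alpha$ is the natural bijection $X/M\to\wh X/\wh M$. This proves (3).
\end{proof}

\subsection{Differentials of models of arithmetic}

An extension of valuation rings means a local inclusion. We use the following theorem of Gabber and Ramero \cite[Section 6.5]{GR}.

\begin{fact}\label{gr}
Let $\cO_0\subseteq\cO$ be an extension of valuation rings. If the fraction field of $\cO_0$ is algebraically closed, then the module of K\"ahler differentials $\Omega_{\cO/\cO_0}$ is torsion-free.
\end{fact}

\begin{lem}\label{val}
Let $\cO_0\subseteq\cO$ be an extension of valuation rings containing $\Q$, with value groups $\Gamma_0\subseteq\Gamma$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\Gamma_0$ is divisible;
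\item[(b)] $\Gamma$ has a least positive element $\gamma$, it lies in $\Gamma_0$, and $\Gamma_0/\Z\gamma$ is divisible.
\end{itemize}
Then $\Omega_{\cO/\cO_0}$ is torsion-free.
\end{lem}
\begin{proof}
The strict henselization of a valuation ring is a valuation ring with the same value group. It is faithfully flat and a direct limit of \'etale algebras \cite{Stacks}. Passing to compatible strict henselizations thus replaces $\Omega_{\cO/\cO_0}$ by a faithfully flat base change, which contains it. So assume that both rings are strictly henselian.

A henselian valued field with divisible value group and algebraically closed residue field of characteristic zero is algebraically closed \cite{EP}. Hence Fact~\ref{gr} settles case (a).

In case (b), take $u\in\cO_0$ of value $\gamma$. For $a_i$ in the fraction field of $\cO$, the nonzero terms of $\sum_{i<n}a_iu^{i/n}$ have values in distinct cosets of $\Gamma$. Since $\gamma$ is the least positive value, the sum has non-negative value exactly when all $a_i\in\cO$. So $\cO[X]/(X^n-u)$ is a valuation ring with value group $\Gamma+\Z\gamma/n$. The same holds for $\cO_0$.

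Adjoining a compatible system of roots of $u$ gives an extension of valuation rings $\cO_0'\subseteq\cO'=\cO\otimes_{\cO_0}\cO_0'$. The value group $\Gamma_0+\Q\gamma$ of $\cO_0'$ is divisible, so its fraction field is algebraically closed. By Fact~\ref{gr}, $\Omega_{\cO/\cO_0}\otimes_\cO\cO'=\Omega_{\cO'/\cO_0'}$ is torsion-free. It contains $\Omega_{\cO/\cO_0}$ by faithful flatness.
\end{proof}

\begin{prop}\label{omega}
If $R_0\preceq R$ are models of $Th(\Z)$, then $\Omega=\Omega_{R/R_0}$ is a $\Q$-vector space and a torsion-free $R$-module.
\end{prop}
\begin{proof}
Fix $n\ge1$. Write $r\in R$ as $nr'+j$ with $j\in\Z$, and put $D(r)=dr'$. This does not depend on $j$, it is additive, and it vanishes on $R_0$. Since
\[
r_1r_2=n(nr_1'r_2'+j_1r_2'+j_2r_1')+j_1j_2,
\]
we have $D(r_1r_2)=r_1D(r_2)+r_2D(r_1)$. So $D$ induces an endomorphism of $\Omega$, and this is inverse to multiplication by $n$. Thus $\Omega$ is a module over $R\otimes\Q$.

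It now suffices to show that $\Omega_{\mathfrak q}$ is torsion-free for each prime $\mathfrak q$ of $R$ with $\mathfrak q\cap\Z=0$. We have $\Omega_{\mathfrak q}=\Omega_{\cO/\cO_0}$, where $\cO=R_{\mathfrak q}$ and $\cO_0=(R_0)_{\mathfrak q\cap R_0}$. These are valuation rings containing $\Q$. Let $v$ be the valuation.

Suppose that $r\in\mathfrak q$ is squarefree, and let $0\ne a\in\mathfrak q$. Put $g=\gcd(r,a)$. As in $\Z$, the element $r/g$ is coprime to $a$, so it lies outside $\mathfrak q$. Hence $v(r)=v(g)\le v(a)$. So the value of a squarefree element is either $0$ or the least positive element of $\Gamma$.

For each $n\geq1$, every nonzero element of $R_0$ has the form $\pm b^nr_1\cdots r_{n-1}$ with $b\in R_0$ and squarefree $r_i\in R_0$, again as in $\Z$. The $r_i$ remain squarefree in $R$. Therefore (a) or (b) of Lemma~\ref{val} holds.
\end{proof}

\subsection{Splitting square-zero extensions}

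\begin{prop}\label{split}
Let $\cM$ be a structure that interprets a surjective ring homomorphism $E\to R$ with $R\equiv\Z$. Suppose that its kernel $I$ satisfies $I^2=0$ and is a free $R$-module of finite rank. Then in some elementary extension of $\cM$ the corresponding homomorphism has a section that is a ring homomorphism.
\end{prop}
\begin{proof}
We first prove a finite version.

\smallskip\noindent\emph{Claim.} Let $R_0\preceq R$, let $s_0:R_0\to E$ be a homomorphism lifting the inclusion, and let $F\subseteq R$ be finite. Then there is a map $s:F\to E$ that lifts the inclusion, agrees with $s_0$ on $F\cap R_0$, and preserves all sums and products that stay in $F$.

\smallskip
Let $K_0\subseteq K$ be the fraction fields of $R_0\subseteq R$. The elements of $E\setminus I$ are not zero divisors. Inverting them embeds $E$ in a $K_0$-algebra $E_K$, which is a square-zero extension of $K$ by $I_K=I\otimes_RK$. In characteristic zero $K$ is formally smooth over $K_0$ \cite[Theorem 26.9]{Mat}. So there is a $K_0$-algebra section $t:K\to E_K$.

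For $r\in R$ with a lift $b\in E$, put $\partial r=t(r)-b+I\in I_K/I$. This does not depend on $b$. The identity
\[
t(rr')-bb'=(t(r)-b)t(r')+b(t(r')-b')
\]
shows that $\partial$ is an $R_0$-derivation. It defines an $R$-linear map $\Omega_{R/R_0}\to I_K/I$.

By Proposition~\ref{omega}, the submodule generated by the $dr$, $r\in F$, is free. On this submodule our map therefore lifts to an $R$-linear map $\ell$ into $I_K$. Put $s(r)=t(r)-\ell(dr)$ for $r\in F$. Then $s(r)-b\in I$, so $s(r)$ lies in $E$ and lifts $r$. The other requirements follow from $I_K^2=0$ and the rules for $d$. This proves the claim.

\smallskip
We build an elementary chain $\cM=\cM_1\preceq\cM_2\preceq\cdots$, with interpreted rings $E_j\to R_j$, together with homomorphisms $s_j:R_{j-1}\to E_j$ lifting the inclusions. Start with $R_0=\Z$ and the canonical map $s_1$. Given $s_j$, the claim and compactness give $\cM_{j+1}$ and a homomorphism $s_{j+1}:R_j\to E_{j+1}$ that extends $s_j$ and lifts the inclusion. In the union of the chain, $\bigcup_js_j$ is a section.
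\end{proof}

\subsection{Proof of Theorem~\ref{rings}}

Suppose that $P\preceq A$. The solutions in $P$ of a homogeneous linear equation over $P$ are generated by finitely many of them. The same solutions then generate all solutions in $A$, so $A$ is flat by the equational criterion.

A minimal prime $\p$ is finitely generated, so $P/\p\preceq A/\p A$. The formula defining $\Z$ in $P/\p$ defines a subring $R_\p\equiv\Z$ of $A/\p A$. A $\Z$-basis of $P/\p$ is an $R_\p$-basis of $A/\p A$, since this is a first-order statement. So $A$ is a deformation.

Conversely, let $A$ be a deformation. Write $C=\prod C_i$ with $C_i$ local, and let $P_i$ be the image of $P$ in $C_i$. Then $A_i=P_i\otimes_PA$ is a deformation of $P_i$. Put $\wt P=\prod P_i$ and $\wt A=\prod A_i$, and choose $n\geq1$ with $n\wt P\subseteq P$. By flatness $A\subseteq\wt A$, and Lemma~\ref{finite}(1) applied to $P/n\wt P$ gives
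\begin{equation}\label{glue}
A=P+n\wt A.
\end{equation}
So one formula with parameters from $P$ defines both $P$ in $\wt P$ and $A$ in $\wt A$. It therefore suffices to prove that $P_i\preceq A_i$ for every $i$.

Assume then that $P$ has a unique minimal prime $J$. It is nilpotent, and $A/JA=(P/J)\otimes R$ with $R\equiv\Z$. Put $J_j=P\cap(JC)^j$, so that $J_0=P$ and $J_1=J$. Each $J_j/J_{j+1}$ is a $P/J$-module whose additive group is free of finite rank. By flatness,
\begin{equation}\label{layers}
J_jA/J_{j+1}A\cong(J_j/J_{j+1})\otimes R.
\end{equation}
We may replace $A$, with $R$ named by a predicate, by an elementary extension. This preserves the hypotheses, and the conclusion descends to $A$.

Suppose that the inclusion $R\to A/JA$ has been lifted to a homomorphism $s:R\to A/J_jA$, where $j\geq1$. Let $E$ be the preimage of $s(R)$ in $A/J_{j+1}A$. By \eqref{layers}, Proposition~\ref{split} applies to $E\to R$ in the structure $(A,R,s)$. In an elementary extension we thus obtain a lift $R\to A/J_{j+1}A$.

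After finitely many steps we have a lift $R\to A$. The induced map $P\otimes R\to A$ is bijective on each layer \eqref{layers}, so it is an isomorphism. Finally $P\preceq P\otimes R$, because coordinates in a basis of $P$ interpret these rings in $\Z\preceq R$ by the same formulas. \qed

\medskip
The argument after \eqref{glue} also shows that $P+n\prod(P_i\otimes R_i)$ is a deformation of $P$ for any rings $R_i\equiv\Z$. If $P$ is reduced, \eqref{glue} shows that there are no others.

\section{The groups $G(\h,\theta)$}\label{groups}

From now on $P$ is the ring of scalars of $G$, and $A$ is a deformation of $P$. The letters $\beta$, $\delta$, $\pi$ also denote the maps obtained by extension of scalars.

\subsection{Definition of the groups}

\begin{defn}\label{form}
An \emph{$A$-form} of $\g$ consists of a $\Q$-space $\h\supseteq W_A$, a surjective linear map $\pi:\h\to V_A$ extending $\delta$, and a linear map $\theta:\h\to\wh\g$, such that
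\begin{itemize}
\item[(F1)] $\theta=\alpha$ on $W_A$, and $\pi\theta=\alpha\pi$;
\item[(F2)] $\theta(\ker\pi)$ is dense in $\wh\z$;
\item[(F3)] if $\z\subseteq\g'$, then $\ker\pi\subseteq W_A$.
\end{itemize}
We give $\h$ the bracket $[x,y]=\beta(\pi x,\pi y)$ and put
\[
G(\h,\theta)=\{(x,g)\in\h\times\wh G:\theta(x)=\rho(g)\}.
\]
\end{defn}

Iterated brackets in $\h$ are the $A$-multilinear extensions of those on $V$. So $\h$ is a nilpotent Lie algebra. Flatness keeps the map $V\to\Hom_C(V,W)$ injective, so $\beta$ remains non-degenerate. Hence
\[
Z(\h)=\ker\pi,\qquad \h'=W_A,\qquad Z(\h)\cap\h'=N_A.
\]
By (F1), $\theta$ is a Lie homomorphism, so $G(\h,\theta)$ is a group. The first projection is its Mal'cev completion. By \eqref{square}, the $P$-form given by the inclusion $\g\subseteq\wh\g$ yields $G$ itself.

All $A$-forms can be written down directly. Choose a complement $U$ of $\delta(W_A)$ in $V_A$ and a $\Q$-space $B$, with $B=0$ if $\z\subseteq\g'$. Put $\h=W_A\oplus U\oplus B$ and $\pi(w,u,b)=\delta w+u$. On $U$, let $\theta$ be any linear lift of $\alpha:U\to\wh V$ to $\wh\g$. On $B$, let it be any linear map to $\wh\z$ whose image is dense modulo $\wh N$. In particular $A$-forms exist for every $A$.

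\subsection{Ultrapowers}

Fix an ultrafilter. By Theorem~\ref{rings}, $A^*$ is again a deformation of $P$. Call $(x_i)\in\h^*$ \emph{bounded} if almost all $\theta(x_i)$ lie in one compact set. Let $\h^\sharp$ be the algebra of bounded elements, and let $\theta^\sharp(x_i)=\lim\theta(x_i)$, the limit along the ultrafilter.

\begin{lem}\label{ultra}
The pair $(\h^\sharp,\theta^\sharp)$ is an $A^*$-form, and $G(\h,\theta)^*\cong G(\h^\sharp,\theta^\sharp)$. If the ultrafilter is regular on an infinite cardinal $\kappa\geq|\h|$, then moreover
\begin{itemize}
\item[(a)] $\theta^\sharp(Z(\h^\sharp))=\wh\z$ and $\theta^\sharp(N_{A^*})=\wh N$;
\item[(b)] if $\z\not\subseteq\g'$, then $Z(\h^\sharp)/N_{A^*}$ has dimension $2^\kappa$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{finite}(3), the elements of $(V_A)^*$ that are bounded with respect to $\alpha$ form the space $((V_0)_A)^*\otimes\Q$. This equals $V_{A^*}$, since $V_0$ is a finitely presented $P$-module. By the uniqueness in Lemma~\ref{finite}(2), $\lim\alpha$ is the map $\alpha$ for $A^*$. The same applies to $W$.

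Let $v\in(V_0)_A$ and $\pi x=v$. Then $\theta(x)\in\wh L+\wh\z$. By (F2) we can change $x$ by an element of $\ker\pi$ so that $\theta(x)\in\wh L$. Hence $\pi:\h^\sharp\to V_{A^*}$ is onto. Conditions (F1)--(F3) are inherited from $\h$.

Consider the homomorphism $G(\h,\theta)^*\to G(\h^\sharp,\theta^\sharp)$ that sends $((x_i,g_i))$ to $((x_i),\lim g_i)$. For an element of its kernel, almost all $g_i$ lie in the finite group $T$, so almost all equal their limit $1$. Thus it is injective.

Now let $((x_i),g)\in G(\h^\sharp,\theta^\sharp)$. Since $\rho(\wh G)$ is open, $\theta(x_i)=\rho(g_i)$ for almost all $i$ and suitable $g_i$. Then $g=(\lim g_i)t$ with $t\in T$, and $((x_i,g_it))$ is a preimage.

Along a countably incomplete ultrafilter, every point in the closure of a subset of $\wh\g$ is the limit of a bounded family from that subset. So (a) follows from (F2) and the density of $N$ in $\wh N$.

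If $\z\not\subseteq\g'$, then (F2) provides $z\in Z(\h)\setminus N_A$. The subgroup $\Z^*z$ is bounded, has cardinality $2^\kappa$, and meets $N_{A^*}$ trivially. Since $|\h^*|=2^\kappa$, we get (b).
\end{proof}

For the form $\g\subseteq\wh\g$ we have $\g^\sharp=L^*\otimes\Q$. In this case we write $\st$ for the limit maps.

\section{Characterization of the groups elementarily equivalent to $G$}\label{char}

A group $H\equiv G$ need not contain an elementary copy of $G$. We shall show that it does contain a copy of $\B$, placed compatibly with $\wh G$.

\subsection{Definability of bases}

\begin{lem}\label{interp}
The Lie ring $L$ and the structure $\B$ are interpretable in $G$ without parameters, together with the natural maps $\rho^{-1}(L)\to L\to V_0$ and $W_0\to L$.
\end{lem}
\begin{proof}
The subgroup $T$ is defined by $x^{|T|}=1$, so $\rho(G)$ is interpretable. Choose $n\geq2$ such that every element of $\Lambda$ is a sum of $n$ elements of $\rho(G)$. By the definition of the Mal'cev completion, applied to free nilpotent groups, there are $d\geq1$ and group words $w,w'$ such that
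\[
d(x_1+\dots+x_n)=w(x_1,\dots,x_n),\qquad d[x,y]=w'(x,y)
\]
in $\g$. Roots are unique in $\rho(G)$, so these identities define $L$ and its Lie operations.

If $e_1,\dots,e_r$ is a basis of $V_0$, then every element of $W_0$ has the form $\sum\beta(e_j,y_j)$ with $y_j\in V_0$, and only $0$ is orthogonal to all the $e_j$. Thus $V_0$ and $W_0$ are interpretable.

For $P$ we follow~\cite{Mya}. Take any tuple $\bar e$ with the two properties just stated. An element $(\phi,\psi)\in P$ is recovered from the elements $u_j=\phi e_j$. Indeed, $\phi x$ is the unique $y$ with $\beta(y,e_j)=\beta(x,u_j)$ for all $j$, and $\psi\sum\beta(e_j,y_j)=\sum\beta(u_j,y_j)$. It is a first-order condition on $(\bar e,\bar u)$ that $\bar e$ has the two properties and that these rules define an element of $P$. Equality, the ring operations and the actions are then definable on such codes.
\end{proof}

The next lemma is related to the finite axiomatizability results of~\cite{MOS}.

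\begin{lem}\label{orbit}
Let $\bar b$ be a tuple made of $\Z$-bases of $P$, $V_0$ and $W_0$. Its orbit under $\Aut(\B)$ is definable without parameters.
\end{lem}
\begin{proof}
Finitely many equations in $\bar b'$ express that $\bar b\mapsto\bar b'$ extends to an endomorphism $\sigma$ of $\B$. Let $J$ be the nilradical of $P$, which is definable. For each primitive idempotent of $C$, fix a nonzero integer multiple $p_i\in P$. Impose the conditions:
\begin{itemize}
\item $\sigma(p_i)\notin J$ for all $i$;
\item $\sigma(J)$ generates the ideal $J$;
\item $\sigma(V_0)$ and $\sigma(W_0)$ generate $V_0$ and $W_0$ as $P$-modules.
\end{itemize}
They are first-order in $\bar b'$ and hold for automorphisms.

Conversely, suppose that they hold. By the first, $\sigma$ is injective on $(P/J)\otimes\Q$. This is a product of number fields, so $\sigma$ induces on it an automorphism of finite order. Hence $P=\sigma(P)+J$. The second condition now gives $J=\sigma(J)+J^2$, and so $J^k=\sigma(J^k)+J^{k+1}$ for all $k\geq1$. As $J$ is nilpotent, $\sigma(P)=P$. By the third condition, $\sigma$ is onto in all three sorts. A surjective endomorphism of a lattice is bijective.
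\end{proof}

Let $\Pi$ be the profinite group of pairs $(\sigma_V,\sigma_W)\in\Aut(\wh V_0)\times\Aut(\wh W_0)$ compatible with $\beta$ and $\delta$. Both $\Aut(\B)$ and $\Aut(\wh G)$ map to $\Pi$. Let $\Pi_0$ be the image of $\Aut(\wh G)$.

\begin{lem}\label{open}
The subgroup $\Pi_0$ is open in $\Pi$.
\end{lem}
\begin{proof}
Write $\g=W\oplus B\oplus U$ with $B\subseteq\z$ and $W\oplus B=W+\z$. Fix a linear section $s$ of $\pi:\g\to V$. For $\sigma\in\Pi$, define a $\wh\Q$-linear map $\wt\sigma$ on $\wh\g$ by
\[
\wt\sigma(w+b+u)=\sigma_Ww+b+u+s(\sigma_V-1)\pi u.
\]
Then $\pi\wt\sigma=\sigma_V\pi$ and $\wt\sigma=\sigma_W$ on $\wh W$, so $\wt\sigma$ preserves brackets. Its determinant is $\det\sigma_W$ times the determinant of $\sigma_V$ on $\wh V/\delta\wh W$, and so is a unit of $\wh\Z$. Given $k\geq1$, for all $\sigma$ close enough to $1$ we have $(\wt\sigma-1)\wh L\subseteq k\wh L$. Then $\wt\sigma$ is an automorphism of $\wh L$, and its inverse is also congruent to $1$ modulo $k$.

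Choose an open normal subgroup $O$ of $\wh G$ with $O\cap T=1$. The set $\rho(O)$ is open and $\rho(\wh G)$ is compact. So for $\sigma$ close enough to $1$,
\[
x^{-1}\,\wt\sigma^{\pm1}(x)\in\rho(O)\qquad\text{for all }x\in\rho(\wh G).
\]
Let $\tau(g)$ be the unique element of $gO$ with $\rho\tau(g)=\wt\sigma\rho(g)$. By uniqueness $\tau$ is a homomorphism. It is continuous, and the same construction with $\wt\sigma^{-1}$ gives its inverse. It induces $\sigma$, so $\sigma\in\Pi_0$.
\end{proof}

Fix a finite generating tuple $\bar g$ of $G$ such that $\rho(g_1),\dots,\rho(g_r)$ lie in $L$ and project to a basis of $V_0$.

\begin{lem}\label{basis}
There is a formula $\Phi(\bar x)$, true of $\bar g$, with the following property. If $G\models\Phi(\bar h)$, then $\rho(h_j)\in L$ for $j\le r$, and there is $\sigma\in\Aut(\B)$ such that $\sigma\pi\rho(g_j)=\pi\rho(h_j)$ for $j\le r$ and the image of $\sigma$ lies in $\Pi_0$.
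\end{lem}
\begin{proof}
Without the clause about $\Pi_0$, the property is expressed by a formula $\Phi_0$, by Lemmas~\ref{interp} and~\ref{orbit}. The automorphism $\sigma$ is determined by $\bar h$.

List the formulas true of $\bar g$ as $\Phi_0,\Phi_1,\dots$, and suppose that no finite conjunction of them works. Then there are tuples $\bar h^{(n)}$ satisfying $\Phi_0,\dots,\Phi_n$ whose automorphisms $\sigma_n$ map outside $\Pi_0$. Passing to a subsequence, assume that $\bar h^{(n)}$ converges to a tuple $\bar h$ in $\wh G$.

The tuple $\bar h$ satisfies every relation satisfied by $\bar g$. Since $G$ has finite commutator width, generating $G$ modulo $G'G^p$ is a first-order property for each prime $p$. So $\bar h$ generates the finite quotient $G/G'G^p$ for every $p$, and hence topologically generates the pronilpotent group $\wh G$.

Therefore $\bar g\mapsto\bar h$ extends to a surjective endomorphism $\tau$ of $\wh G$, which is an automorphism. The $\sigma_n$ converge to $\tau$ on a basis of $V_0$. They then converge on $W_0$ as well, so they converge in $\Pi$ to an element of $\Pi_0$. This contradicts Lemma~\ref{open}.
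\end{proof}

\subsection{The characterization theorem}

\begin{thm}\label{nec}
If $H\equiv G$, then $H\cong G(\h,\theta)$ for an $A$-form $(\h,\theta)$ over some deformation $A$ of $P$.
\end{thm}
\begin{proof}
Embed $H$ elementarily in an ultrapower $G^*$. By Lemma~\ref{ultra}, $G^*=G(\g^\sharp,\st)$, and we write $\rho$ for its first projection. The formulas of Lemma~\ref{interp} define in $H$ elementary substructures $L(H)\preceq L^*$ and $\B(H)\preceq\B^*$. Put $\h=\Q L(H)\subseteq\g^\sharp$.

Since $m\rho(H)\subseteq L(H)$, we have $\rho(H)\subseteq\h$. Conversely, let $g\in G^*$ with $\rho(g)\in\h$. The finite definable group $T$ lies in $H$, so $g^n\in H$ for some $n\geq1$. The equation $x^n=g^n$ has at most $|T|$ solutions in $G^*$, so all of them lie in $H$. Hence
\begin{equation}\label{H}
H=\{(x,g)\in\h\times\wh G:\st(x)=\rho(g)\}.
\end{equation}

Choose a tuple $\bar h$ in $H$ satisfying $\Phi$, and represent it by tuples $\bar h_i$ in $G$ satisfying $\Phi$. Lemma~\ref{basis} gives $\sigma_i\in\Aut(\B)$ and $\tau_i\in\Aut(\wh G)$ with the same image in $\Pi$. Let $\sigma=(\sigma_i)\in\Aut(\B^*)$ and $\tau=\lim\tau_i\in\Aut(\wh G)$. By continuity,
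\begin{equation}\label{intertwine}
\st\circ\,\sigma=\tau\circ\st\qquad\text{on }V_0^*\text{ and }W_0^*.
\end{equation}
The map $\sigma$ sends our basis of $V_0$ into $\B(H)$. Every element of $\B$ is definable from that basis, so $\sigma(\B)\subseteq\B(H)$. It follows that
\[
\B\preceq\sigma^{-1}\B(H)\preceq\B^*.
\]
Let $A$ be the ring of the middle structure. By Theorem~\ref{rings} it is a deformation of $P$. Finite presentations of the $P$-modules $V_0$ and $W_0$ are first-order statements with parameters in $\B$. So the other two sorts are $(V_0)_A$ and $(W_0)_A$, with $\beta$ and $\delta$ extended by scalars. On them $\st=\alpha$, by Lemma~\ref{finite}(2).

Embed $W_A$ in $\h$ by $\sigma$, take $\sigma^{-1}\pi:\h\to V_A$ as the projection, and put $\theta=\tau^{-1}\circ\st$. The bracket of Definition~\ref{form} is then the given bracket of $\h$, and (F1) follows from \eqref{intertwine}.

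For each $n$, the center of $L(H)$ meets all of the finitely many cosets of $nZ(L^*)$ in $Z(L^*)$. So its image under $\st$ is dense in $\wh{Z(L)}$, and (F2) follows. If $\z\subseteq\g'$, then $nZ(L)\subseteq W_0$ for some $n\geq1$. This passes to $H$ and gives (F3).

Finally, by \eqref{H}, the map $(x,g)\mapsto(x,\tau^{-1}g)$ is an isomorphism of $H$ onto $G(\h,\theta)$.
\end{proof}

\section{Forms and elementary equivalence}\label{conv}

\begin{lem}\label{unique}
Let $(\h_1,\theta_1)$ and $(\h_2,\theta_2)$ be $A$-forms with $\theta_j(Z(\h_j))=\wh\z$ and $\theta_j(N_A)=\wh N$. Suppose that the spaces $Z(\h_j)/N_A$ have the same dimension, either $0$ or greater than $2^{\aleph_0}$. Then $G(\h_1,\theta_1)\cong G(\h_2,\theta_2)$.
\end{lem}
\begin{proof}
Choose a linear complement $Y$ of $\wh N$ in $\wh\z$. Changing basis vectors by elements of $N_A$, we find complements $B_j$ of $N_A$ in $Z(\h_j)$ with $\theta_j(B_j)\subseteq Y$. Then $\theta_j(B_j)=Y$. As $\dim Y\le2^{\aleph_0}$, the two maps $B_j\to Y$ have kernels of equal dimension. So there is a linear bijection $\eta:B_1\to B_2$ with $\theta_2\eta=\theta_1$. Extend it by the identity on $W_A$.

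Take a basis $(x_k)$ of a complement of $W_A\oplus B_1$ in $\h_1$. Choose $y_k\in\h_2$ with $\pi y_k=\pi x_k$. By (F1),
\[
\theta_1x_k-\theta_2y_k\in\wh\z=\theta_2(Z(\h_2)),
\]
so we may assume that $\theta_2y_k=\theta_1x_k$. Put $\eta x_k=y_k$.

The resulting linear bijection $\eta:\h_1\to\h_2$ commutes with $\pi$ and fixes $W_A$, so it is a Lie isomorphism. Since $\theta_2\eta=\theta_1$, the map $(x,g)\mapsto(\eta x,g)$ is the required isomorphism.
\end{proof}

\begin{thm}\label{suff}
For every deformation $A$ of $P$ and every $A$-form $(\h,\theta)$, we have $G(\h,\theta)\equiv G$.
\end{thm}
\begin{proof}
By Theorem~\ref{rings} and the Keisler--Shelah theorem, there is an ultrafilter for which $A^*\cong P^*$ as $P$-algebras. By Lemma~\ref{ultra}, the groups $G(\h,\theta)^*$ and $G^*$ then come from forms over one and the same deformation.

Take a further ultrapower of both groups, by a regular ultrafilter on a cardinal $\kappa$ that is at least $2^{\aleph_0}$ and at least the cardinality of both forms. By Lemma~\ref{ultra} and (F3), the new forms satisfy the hypotheses of Lemma~\ref{unique}. So $G(\h,\theta)$ and $G$ have isomorphic elementary extensions.
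\end{proof}

Theorems~\ref{nec} and~\ref{suff} together prove Theorem~\ref{main}.

\section{Models that are not abelian deformations of Hall completions}\label{abel}

\subsection{Abelian deformations}

Let $H$ be a torsion-free nilpotent group, viewed inside its Mal'cev completion $\h$. Let $Q$ be the image of $H$ in $\h/(\h'+Z(\h))$, and write $\bar x$ for the image of $x$. For a normalized symmetric 2-cocycle $f:Q\times Q\to Z(H)$, the \emph{abelian deformation} $H_f$ is the set $H$ with the product
\[
x*y=xy\,f(\bar x,\bar y).
\]
For the Hall completion of a free nilpotent group of rank $n$ over $R$, we have $Q=R^n$. Since $\Ext$ commutes with finite direct sums, the groups $H_f$ are then those of \cite{MS09,MS11}.

As $Z(\h)$ is divisible, these cocycles are exactly the functions
\[
f(a,b)=\mu(a)+\mu(b)-\mu(a+b),
\]
where $\mu:Q\to Z(\h)$ is additive modulo $Z(H)$ and $\mu(0)=0$. The map $x\mapsto x+\mu(\bar x)$ is an isomorphism of $H_f$ onto a subgroup $H^\mu$ of $\h$ containing $Z(H)$. In particular, $H_f$ has the same Mal'cev completion as $H$.

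When $G$ is torsion-free, we identify $\wh G$ with $\rho(\wh G)$, and $G(\h,\theta)$ with the subgroup $\theta^{-1}(\wh G)$ of $\h$.

\begin{prop}\label{cocycle}
Let $G$ be torsion-free and let $H=G(\h,\theta)$. Up to isomorphism, the abelian deformations of $H$ are exactly the groups $G(\h,\theta+\lambda)$, where $\lambda:\h/(\h'+Z(\h))\to\wh\z$ is linear.
\end{prop}
\begin{proof}
The group $Y=\wh G\cap\wh\z$ is compact and open in $\wh\z$. By (F2), $\theta$ induces an isomorphism $Z(\h)/Z(H)\to\wh\z/Y$. Say that $\lambda$ and $\mu$ \emph{match} if $\lambda+\theta\mu$ maps $Q$ into $Y$.

By the isomorphism just noted, every $\lambda$ has a matching $\mu$. Since $Q$ is torsion-free and $Y$ is compact, $\Ext(Q,Y)=0$ \cite{Fuchs}. So every homomorphism $Q\to\wh\z/Y$ lifts to $\wh\z$, and every $\mu$ has a matching $\lambda$.

Suppose that they match. For $x\in\h$ with $\bar x\in Q$,
\[
(\theta+\lambda)(x+\mu(\bar x))\in\theta(x)+Y.
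\]
So $x\in H$ if and only if $x+\mu(\bar x)\in G(\h,\theta+\lambda)$. Every $y\in G(\h,\theta+\lambda)$ satisfies $\theta(y)\in\wh G\,\wh\z=\wh G\,\theta(Z(\h))$, and therefore $\bar y\in Q$. Hence $G(\h,\theta+\lambda)=H^\mu$.
\end{proof}

To distinguish the models we use the ring $C(\h)$.

\begin{lem}\label{recover}
If $\h$ is an $A$-form, then $C(\h)\cong A\otimes\Q$. If $R$ is a domain of characteristic zero, then $C(\g\otimes R)\cong C\otimes R$.
\end{lem}
\begin{proof}
The ring $C(\h)$ is commutative and contains the operators from $A$, so its elements are $A$-linear. The ring $C$ is the kernel of the $C$-linear map
\[
\End_CV\times\End_CW\longrightarrow\Hom_C(V\otimes_CV,W)\times\Hom_C(W,V)
\]
given by its defining equations. Kernels, and $\Hom$ of finitely presented modules, commute with flat base change. So $C(\h)=C\otimes_PA$. Only the flatness of $A$ was used, and the case $A=P\otimes R$ gives the second statement.
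\end{proof}

\subsection{A deformation that does not split}

Let $R$ be a countable nonstandard model of $Th(\Z)$. Put $S=R\otimes\Q$, and let $K$ be the fraction field of $R$.

\begin{lem}\label{der}
There is a derivation $\partial:R\to K/R$ whose composite with $K/R\to K/S$ does not lift to a derivation $R\to K$.
\end{lem}
\begin{proof}
By Proposition~\ref{omega}, $\Omega=\Omega_{R/\Z}$ is a torsion-free $S$-module. Let $e>0$ be an element of $R$ divisible by all standard positive integers, and put $a=2^e$. Nonstandard elements are transcendental over $\Q$, so $da\ne0$. Let $X=\Omega\cap K\,da$.

\smallskip\noindent\emph{The $S$-module $X$ is not cyclic.} Suppose that $X=S\omega$ and $da=c\omega$. We may assume that $c\in R$. Write $c=2^fc'$ with $c'$ odd. For standard $n\geq1$ and $b=2^{e/n}$ we have $da=nb^{n-1}db$ and $db\in X$. So $b^{n-1}$ divides $c$ in $S$, which gives $f\geq e-2e/n$.

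Thus $k=\max(e-f,0)$ satisfies $nk\le2e$ for every standard $n$. It follows that in $S'=S[2^{-k}]$ the element $a$ divides $c$ but is not a unit. Hence $da\in a\Omega_{S'/\Q}$. The same relation holds in some finitely generated $\Q$-subalgebra $S''$ of $S'$ containing $a$.

Normalize $S''$, localize at a height one prime containing $a$, and complete. This embeds $S''$ in a power series ring $F[[t]]$ over a field of characteristic zero, with $a$ of positive order. The relation says that $a$ divides $da/dt$. This is impossible, since $da/dt$ has smaller order than $a$.

\smallskip\noindent\emph{Construction of $\partial$.} Since $R$ is a countable B\'ezout domain, $X=\bigcup_n R\omega_n$, where $\omega_n=c_n\omega_{n+1}$ and $0\neq c_n\in R$. By the previous step, infinitely many $c_n$ are non-units of $S$.

An $R$-linear map $X\to K/R$ is a sequence $(y_n)$ in $K/R$ with $y_n=c_ny_{n+1}$. Whenever $c_n$ is a non-unit of $S$, there are two choices for $y_{n+1}$ that differ by $1/c_n\notin S$. So these maps induce uncountably many maps $X\to K/S$. Since $\Hom_R(X,K)$ is countable, one of the induced maps does not lift to $K$. Fix a map $X\to K/R$ inducing it.

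We extend this map to $\Omega$ by adjoining countably many generators, one at a time. The module $\Omega/X$ is torsion-free, so its finitely generated submodules are free. Each step is therefore a finitely presented cyclic extension, with quotient $R/rR$ for some $r$. The map extends at each step because $K/R$ is a divisible $R$-module. The resulting map $\Omega\to K/R$ gives $\partial$.
\end{proof}

\begin{thm}\label{nonsplit}
Suppose that $C$ is not reduced. Then there is a group $H\equiv G$, with Mal'cev completion $\h$, such that the projection of $C(\h)$ onto its quotient by the nilradical has no section that is a ring homomorphism. If $G$ is torsion-free, $H$ is not an abelian deformation of a Hall completion of $G$ over any binomial domain.
\end{thm}
\begin{proof}
With $\partial$ as in Lemma~\ref{der} and $\eps^2=0$, put
\[
E=\{r+\eps x\in K[\eps]:\ r\in R,\ x+R=\partial r\}.
\]
This is a $\Z[\eps]$-algebra with $E/\eps E=R$, in which the annihilator of $\eps$ is $\eps E$. By the local criterion \cite[Theorem 22.3]{Mat}, it is flat over $\Z[\eps]$.

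Let $J$ be the nilradical of $C$. Identify $\eps$ with a nonzero element of $P\cap J$ such that $\eps J=0$. Then $A=P\otimes_{\Z[\eps]}E$ is a deformation of $P$, with all $R_\p=R$. Let $H=G(\h,\theta)$ for any $A$-form. Then $H\equiv G$ and $C(\h)\cong A\otimes\Q$. The quotient of this ring by its nilradical is $(C/J)\otimes R$.

Suppose that there is a section. Restrict it to $R$ and compose with the natural map $A\otimes\Q\to C\otimes K$. Since $\eps J=0$, we obtain a ring homomorphism $\phi:R\to C\otimes K$ with
\[
\phi(r)\in r+\eps x+J\otimes R\qquad\text{whenever }x+R=\partial r.
\]
It extends to a unipotent $C$-algebra automorphism $\Psi$ of $C\otimes K$, and $\log\Psi$ is a derivation. The operator $\Psi-1$ kills $\eps K$ and preserves $J\otimes R$. Therefore
\[
(\log\Psi)(r)\in\eps x+J\otimes R.
\]
Choose a linear map $\ell:C\to\Q$ with $\ell(\eps)=1$. Then $(\ell\otimes1)\log\Psi$ is a derivation $R\to K$ that agrees with $\partial$ modulo $S$. This contradicts Lemma~\ref{der}.

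An abelian deformation of a Hall completion $G^{R'}$ has Mal'cev completion $\g\otimes R'$, whose ring is $C\otimes R'$ by Lemma~\ref{recover}. This ring does have a section, since $C\to C/J$ has one by Wedderburn's theorem. The last assertion follows.
\end{proof}

The theorem applies to $G=UT_3(\Z[\eps])$, where multiplication by $\eps$ is a nonzero nilpotent element of $C$.

\begin{proof}[Proof of Theorem~\ref{range}]
Suppose that $C$ is a field and $\z\subseteq\g'$. Then $P$ is a domain, so its deformations are the rings $P\otimes R$ with $R\equiv\Z$. Let $\theta_0:\g\otimes R\to\wh\g$ be induced by $R\to\wh\Z$. By (F1) and (F3), the $(P\otimes R)$-forms are, up to isomorphism, the pairs $(\g\otimes R,\theta_0+\lambda)$ with $\lambda$ as in Proposition~\ref{cocycle}.

By Lemma~\ref{finite}(3), $R$ is the preimage of $\wh\Z$ in $R\otimes\Q$. So $G(\g\otimes R,\theta_0)$ consists of the elements whose Mal'cev coordinates lie in $R$, that is, it equals $G^R$. Theorem~\ref{main} and Proposition~\ref{cocycle} now give the stated description.

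Conversely, suppose that the description holds. Then every model has Mal'cev completion $\g\otimes R$ for some $R\equiv\Z$. Note that $R\otimes\Q$ is infinite-dimensional unless $R=\Z$.

If $\z\not\subseteq\g'$, there is a $P$-form $\g\oplus\Q$. Its dimension is $\dim\g+1$, which is impossible. So $\z\subseteq\g'$, and in particular $C\neq0$.

If $C$ has at least two local factors, take the deformation $A=P+n\prod(P_i\otimes R_i)$ with $R_1=\Z$ and $R_2$ nonstandard. Then $A\otimes\Q$ is infinite-dimensional and has a nonzero finite-dimensional direct factor. No ring $C\otimes R$ with $R\equiv\Z$ has both properties, so this contradicts Lemma~\ref{recover}.

Thus $C$ is local. By Theorem~\ref{nonsplit} it is reduced, so it is a field.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKNS} M. Aschenbrenner, A. Kh\'elif, E. Naziazeno, T. Scanlon, \emph{The logical complexity of finitely generated commutative rings}, arXiv:1610.04768.
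\bibitem{Bel} O. V. Belegradek, \emph{The model theory of unitriangular groups}, Ann. Pure Appl. Logic 68 (1994).
\bibitem{CK} C. C. Chang, H. J. Keisler, \emph{Model Theory}, 3rd ed., North-Holland, 1990.
\bibitem{EP} A. J. Engler, A. Prestel, \emph{Valued Fields}, Springer, 2005.
\bibitem{Fuchs} L. Fuchs, \emph{Infinite Abelian Groups}, Vol. I, Academic Press, 1970.
\bibitem{GR} O. Gabber, L. Ramero, \emph{Almost Ring Theory}, Lecture Notes in Math. 1800, Springer, 2003; arXiv:math/0201175.
\bibitem{Hall} P. Hall, \emph{The Edmonton Notes on Nilpotent Groups}, Queen Mary College, 1969.
\bibitem{HMR} P. Hilton, G. Mislin, J. Roitberg, \emph{Localization of Nilpotent Groups and Spaces}, North-Holland, 1975.
\bibitem{Mal} A. I. Mal'cev, \emph{On a correspondence between rings and groups}, Mat. Sb. 50 (1960).
\bibitem{Mat} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge University Press, 1986.
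\bibitem{Mya} A. G. Myasnikov, \emph{Definable invariants of bilinear mappings}, Siberian Math. J. 31 (1990).
\bibitem{MOS} A. G. Myasnikov, F. Oger, M. Sohrabi, \emph{Elementary equivalence of rings with finitely generated additive groups}, Ann. Pure Appl. Logic 169 (2018).
\bibitem{MS09} A. G. Myasnikov, M. Sohrabi, \emph{Groups elementarily equivalent to a free 2-nilpotent group of finite rank}, arXiv:0903.2406.
\bibitem{MS11} A. G. Myasnikov, M. Sohrabi, \emph{Groups elementarily equivalent to a free nilpotent group of finite rank}, Ann. Pure Appl. Logic 162 (2011); arXiv:1006.0290.
\bibitem{MS13} A. G. Myasnikov, M. Sohrabi, \emph{Elementary coordinatization of finitely generated nilpotent groups}, arXiv:1311.1391.
\bibitem{Oger} F. Oger, \emph{Cancellation and elementary equivalence of finitely generated finite-by-nilpotent groups}, J. London Math. Soc. 44 (1991).
\bibitem{RZ} L. Ribes, P. Zalesskii, \emph{Profinite Groups}, 2nd ed., Springer, 2010.
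\bibitem{Rob} J. Robinson, \emph{The undecidability of algebraic rings and fields}, Proc. Amer. Math. Soc. 10 (1959).
\bibitem{Seg} D. Segal, \emph{Polycyclic Groups}, Cambridge University Press, 1983.
\bibitem{Soh} M. Sohrabi, \emph{Arbitrary models of the complete first-order theories of FDZ-rings}, arXiv:2603.27730.
\bibitem{Stacks} The Stacks Project, chapter \emph{More on Algebra}, section on extensions of valuation rings.
\bibitem{Szm} W. Szmielew, \emph{Elementary properties of Abelian groups}, Fund. Math. 41 (1955).
\bibitem{Zil} B. I. Zilber, \emph{An example of two elementarily equivalent but not isomorphic finitely generated metabelian groups}, Algebra i Logika 10 (1971).
\end{thebibliography}

\end{document}
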